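\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\N{\mathcal{N}}
\def\E{\mathcal{E}}
\def\O{\mathcal{O}}
\def\Im{\operatorname{Im}}
\def\Re{\operatorname{Re}}

\begin{document}

\title{\bf On the mass-subcritical nonlinear Schr\"odinger equation below $L^2$: sharp a priori bounds and ill-posedness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\small{\bf Abstract}\quad
We consider the equation
$$
iu_t+\Delta u=\pm|u|^\alpha u,\qquad x\in\R^d,\quad 0<\alpha<\frac4d,
$$
with data in $H^s(\R^d)$, $s<0$, assuming neither symmetry nor smallness. For every $d$ and $\alpha$ we find a range of negative $s$ in which solutions obey a priori bounds, every datum has a global solution, and the flow is continuous at each $L^2$ datum. Such results were known for the one-dimensional cubic equation. If $\alpha\le1$ and $d\le2$, or if $\alpha\le\frac2{d+1}$, we determine the threshold: these properties hold for $s>-\frac{\alpha}{2+2\alpha}$, and norm inflation occurs for $s<-\frac{\alpha}{2+2\alpha}$. For the nonlinearity $|u|u$ on the line and on the plane the threshold is thus $-\frac14$. The endpoint is not decided here.}

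\medskip
\noindent{\small{\bf Mathematics Subject Classification:}\quad 35Q55}

\section{Introduction}

The subject of this paper is the initial value problem
\begin{equation}\label{NLS}
iu_t+\Delta u=\mu|u|^\alpha u,\qquad u(0)=u_0,\qquad (t,x)\in\R\times\R^d,
\end{equation}
for data of infinite mass. Throughout, $\mu=\pm1$ and $0<\alpha<4/d$. Tsutsumi \cite{Ts} proved that (\ref{NLS}) is globally well-posed in $L^2$. We write $\Phi(u_0)$ for his solution. The scaling exponent $s_c=\frac d2-\frac2\alpha$ is negative, but the Galilean symmetry obstructs iteration in $H^s$ for all $s<0$. Indeed, the failure of uniform continuity of $\Phi$ below $L^2$ was shown by Kenig, Ponce and Vega \cite{KPV} for focusing equations, and by Christ, Colliander and Tao \cite{CCT1} for sufficiently smooth nonlinearities of either sign. Norm inflation is known at lower regularity, see \cite{CCT1,CDS,Ki}. These results do not say whether, for $s<0$ close to zero, the $H^s$ norm of a solution stays bounded, or whether general $H^s$ data have solutions at all.

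For the one-dimensional cubic equation both questions were answered by Christ, Colliander and Tao \cite{CCT2} and by Koch and Tataru \cite{KT}. Harrop-Griffiths, Killip and Vi\c san \cite{HKV} then used integrability to prove well-posedness for all $s>-\frac12$. Recently Ifrim, Martinez and Tataru \cite{IMT} obtained small data bounds in the same range for a class of non-integrable, defocusing cubic equations on the line. All these arguments use the trilinear form of the nonlinearity. For other powers there is a theory for radial data \cite{Hi,KMMV,BDSW}, where the Galilean symmetry is broken. To our knowledge, if $(d,\alpha)\ne(1,2)$, neither question has been answered for general data at any $s<0$ close to zero.

We first identify an obstruction. Three collinear beams of frequency $N$, length $N$ and mass $M$ have density $M/N$. By a resonant interaction they create, in unit time, a low-frequency wave of $L^2$ norm $M^{1/2}(M/N)^{\alpha/2}$. Taking $M$ slightly smaller than $N^{-2s}$ leads to our first result.

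\begin{thm}[Ill-posedness]\label{T1}
Let $\alpha\le1$ and $s<-\frac{\alpha}{2+2\alpha}$. There are Schwartz functions $u_{0,n}\to0$ in $H^s$ such that
$$\|\Phi(u_{0,n})(t)\|_{H^{s'}}\to\infty\qquad\text{for every } t\in(0,1] \text{ and every } s'\in\R.$$
\end{thm}

The main result shows that this obstruction is sharp for a range of powers in each dimension.

\begin{thm}\label{T2}
Suppose that $d\le2$ and $\alpha\le1$, or that $d\ge3$ and $\alpha\le\frac2{d+1}$. Let $-\frac{\alpha}{2+2\alpha}<s<0$. Then the following hold.
\begin{itemize}
\item[\rm(a)] For all $T,R>0$ there is $C(T,R)$ such that
$$\sup_{|t|\le T}\|\Phi(u_0)(t)\|_{H^s}\le C(T,R)\quad\text{whenever } u_0\in L^2,\ \|u_0\|_{H^s}\le R.$$
\item[\rm(b)] For every $u_0\in H^s$, (\ref{NLS}) has a global distributional solution
$$u\in C(\R;H^s)\cap L^{\max(2,1+\alpha)}_{\rm loc}(\R\times\R^d).$$
\item[\rm(c)] If $u_{0,n},u_0\in L^2$ and $u_{0,n}\to u_0$ in $H^s$, then $\Phi(u_{0,n})\to\Phi(u_0)$ in $C([-T,T];H^s)$ for every $T$. Moreover, $\Phi$ extends to a continuous map from a dense $G_\delta$ subset of $H^s$ containing $L^2$ into $C(\R;H^s)$, and its values are solutions as in {\rm(b)}.
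\end{itemize}
\end{thm}

In this range of powers $s_c\le-1$, so the threshold lies strictly between the scaling and Galilean exponents. For the remaining powers we can still go below $L^2$.

\begin{thm}\label{T3}
For every $d\ge1$ and $0<\alpha<4/d$ there is $\sigma_0(d,\alpha)>0$ such that {\rm(a)}, {\rm(b)} and {\rm(c)} hold for $-\sigma_0<s<0$.
\end{thm}

We do not prove uniqueness in (b). We also leave open the endpoint $s=-\frac{\alpha}{2+2\alpha}$, and the best value of $\sigma_0$ outside the range of Theorem \ref{T2}.

The proof uses no multilinear expansion. By gauge invariance, the nonlinearity acts on a plane wave as a real potential. Hence the transfer of mass from high to low frequencies is bounded pointwise in terms of the local distance of the solution from a plane wave. An interaction Morawetz identity controls this distance, and we close the estimates by a downward induction on the frequency.

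Interaction Morawetz estimates originate in \cite{CKSTT}, and we use the directional form of Planchon and Vega \cite{PV}. Subtracting the local mean frequency is a device of Dodson \cite{Do}. Ifrim and Tataru \cite{IT} propagated frequency localized mass and Morawetz bounds together for cubic equations, as is also done in \cite{IMT}. For $d\ge2$ we need the fractal $L^2$ estimate of Du and Zhang \cite{DZ}. Creating the zero mode by resonance, as in Theorem \ref{T1}, is an idea used for polynomial nonlinearities in \cite{CDS,CK,Ki}.

\medskip
\noindent{\bf Some notation.} We write $A\lesssim B$ for $A\le CB$, and $\langle x\rangle=(1+|x|^2)^{1/2}$. We put
$$
\N(z)=|z|^\alpha z,\quad p=2+\frac4d,\quad \kappa=\frac{4\alpha}{4-d\alpha},\quad
(q_0,r_0)=\Big(\frac{4(\alpha+2)}{d\alpha},\alpha+2\Big),\quad \sigma=-s.
$$
The numbers $K,\lambda,\Lambda\ge1$ are dyadic. Fix a smooth radial $\varphi$ with $0\le\varphi\le1$, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. Let $P_K=\varphi(-i\nabla/K)$, with kernel $\psi_K$, and let $u_K=P_Ku$. Thus $u_K$ contains \emph{all} frequencies up to $K$. We write $x=(x_j,x_j')$ with $x_j'\in\R^{d-1}$. If $d=1$, a norm in $x_j'$ is the absolute value.

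Section 2 introduces the working norms, and Section 3 contains the preliminary estimates. In Section 4 we reduce Theorems \ref{T2} and \ref{T3} to one frequency localized estimate. Theorem \ref{T1} is proved in Section 5, and the frequency localized estimate in Section 6.

\section{Construction of the working norms}

Theorem \ref{T2} contains Theorem \ref{T3} when $\alpha\le\frac2{d+1}$. It therefore suffices to consider two cases.
\begin{itemize}
\item[] {\bf Case I.} $(d,\alpha)$ is as in Theorem \ref{T2} and $0<\sigma<\frac\alpha{2+2\alpha}$. We set $\beta=\alpha$.
\item[] {\bf Case II.} $\alpha>\frac2{d+1}$ and $\sigma>0$ is small in terms of $d,\alpha$. We set $\beta=\frac2{d+1}$.
\end{itemize}
In both cases $0<\beta\le1$, $\sigma<\frac14$ and $\kappa\sigma<1$. Let $\epsilon>0$ be a small number, to be fixed in Section 6, and define
$$
r=\frac2{1-\beta}\in(2,\infty],\qquad \nu=\min\Big(\beta,\frac2{d+1}\Big),\qquad 1-\frac2q=\frac\epsilon2 .
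$$
For a time interval $I$ and $1\le j\le d$ we use the spaces
$$
S_j(I)=L^q_t\big(I;L^2_{x_j}L^r_{x_j'}\big),\qquad S_j^*(I)=L^{q'}_t\big(I;L^2_{x_j}L^{r'}_{x_j'}\big).
$$

Next we measure the distance from a plane wave. Let $v\in L^2$ be nonzero, with $\hat v$ supported in $|\xi|\le2K$. Put
$$\chi_K(y)=\frac{K}{\pi(1+K^2y^2)},\qquad \omega_K(h)=\prod_{j=1}^d\chi_K(h_j),$$
and define, for $y\in\R$,
\begin{equation}\label{mnk}
(m_j,n_j,k_j)(y)=\int_{\R^d}\chi_K(y-x_j)\big(|v|^2,\ \Im(\bar v\partial_jv),\ |\partial_jv|^2\big)\,dx .
\end{equation}
The local mean frequency in the direction $j$ is $\theta_j=n_j/m_j$. We set
\begin{gather*}
v^*(x)=\Big(\int\omega_K(h)|v(x+h)|^2dh\Big)^{1/2},\\
g_j(x)=\frac1K\Big(\int\omega_K(h)\big|\partial_jv(x+h)-i\theta_j(x_j)v(x+h)\big|^2dh\Big)^{1/2},\qquad g=\sum_jg_j,\\
G_K[v]=g\,(v^*)^\alpha,\qquad D_K[v]=\sum_j\int_\R(k_jm_j-n_j^2)\,dy .
\end{gather*}
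For $v=0$ all these quantities are zero.

\begin{lem}\label{L21}
We have $g\lesssim v^*$, $\|v^*\|_{L^p}\le\|v\|_{L^p}$, and
\begin{equation}\label{gv}
\big\|g_j(v^*)^\beta\big\|_{L^2_{x_j}L^{r'}_{x_j'}}^2\lesssim\big(K^{-2}D_K[v]\big)^\beta\|v\|_2^{2-2\beta}.
\end{equation}
\end{lem}

\begin{proof}
Since $\partial_jv=(\partial_j\psi_{2K})*v$, we have $|\partial_jv|^2\lesssim K|\partial_j\psi_{2K}|*|v|^2$. Also $\omega_K*|\partial_j\psi_{2K}|\lesssim K\omega_K$. Hence $(\partial_jv)^*\lesssim Kv^*$ and $k_j\lesssim K^2m_j$. It follows that $|\theta_j|\le(k_j/m_j)^{1/2}\lesssim K$, and so $g\lesssim v^*$. The $L^p$ bound is Young's inequality for $\omega_K*|v|^2$.

Put $E_j=k_j-n_j^2/m_j$, so that $0\le E_j\le k_j$. Since $\theta_j(x_j)$ does not depend on $x_j'$,
$$\int(v^*)^2dx_j'=m_j(x_j),\qquad \int g_j^2\,dx_j'=K^{-2}E_j(x_j).$$
As $1/r'=(1+\beta)/2$, H\"older's inequality bounds the left side of (\ref{gv}) by
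$$
K^{-2}\int E_jm_j^\beta\,dy\le\Big(K^{-2}\int E_jm_j\,dy\Big)^\beta\Big(K^{-2}\int k_j\,dy\Big)^{1-\beta}.
$$
Finally $\int k_j\,dy\le4K^2\|v\|_2^2$.
\end{proof}

\section{Some Preliminary Estimates}

We begin with the linear flow. The following is \cite[Corollary 1.7]{DZ}, with the dimension parameter equal to $2$.

\begin{lem}[Du--Zhang]\label{LDZ}
Let $R\ge1$, and let $X$ be a union of lattice unit cubes contained in a ball of radius $R$ in $\R^{1+d}$. Suppose that each ball of radius $\rho\ge1$ contains at most $J\rho^2$ of these cubes. If $\hat f$ is supported in the unit ball, then for every $\delta>0$,
$$\|e^{it\Delta}f\|_{L^2(X)}\le C_\delta(JR)^{\frac1{d+1}}R^\delta\|f\|_2 .$$
\end{lem}

By rescaling, the unit ball may be replaced by any fixed ball.

\begin{lem}\label{Llin}
Let $\lambda^{-2}\le\tau\le1$, $|I|\le\tau$, and let $\hat f$ be supported in $|\xi|\le4\lambda$. Then
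\begin{equation}\label{B}
\|e^{it\Delta}f\|_{S_j(I)}\lesssim B\|f\|_2,\qquad
B:=\lambda^{\epsilon+\frac{(d-1)(\beta-\nu)}2}\,\tau^{\frac12-\frac{(d-1)\nu}4}.
\end{equation}
\end{lem}

\begin{proof}
Let first $\hat f$ be supported in $|\xi|\le4$, and let $w=e^{it\Delta}f$. We claim that for integers $R\ge1$ and all $\delta>0$,
\begin{equation}\label{unit}
\|w\|_{L^2_t([0,R];L^2_{x_j}L^r_{x_j'})}\lesssim_\delta R^{\frac12-\frac{(d-1)\nu}4+\delta}\|f\|_2 .
\end{equation}
This is trivial for $d=1$. For $d\ge2$ it suffices to treat $r=r_*:=\frac{2(d+1)}{d-1}$, where $\beta=\nu=\frac2{d+1}$ and the exponent of $R$ is $\frac1{d+1}+\delta$. Larger $r$ then follow from Bernstein's inequality. Smaller $r$ follow by interpolation with the trivial bound $R^{1/2}$ at $r=2$.

Let $Q\subset\R^d$ be a lattice cube of side $R$. Group the unit cubes of $[0,R]\times Q$ into columns, according to their projections to the $(t,x_j)$ plane. In each column $\mathfrak c$, list the suprema of $|w|$ over the unit cubes as $w_{\mathfrak c}(1)\ge w_{\mathfrak c}(2)\ge\cdots$. Let $X$ consist of the first $J$ cubes of every column. A ball of radius $\rho$ contains $O(J\rho^2)$ of them. Apply Lemma \ref{LDZ} to $w$ and its derivatives of order at most $d+1$, and use Sobolev's embedding on unit cubes. This gives
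$$
J\sum_{\mathfrak c}w_{\mathfrak c}(J)^2\lesssim(JR)^{\frac2{d+1}}R^{\delta}\|f\|_2^2 .
$$
Since $2/r_*=1-\frac2{d+1}$, summing over the $O(\log 2R)$ dyadic values of $J$ yields
$$
\|w\|_{L^2_tL^2_{x_j}L^{r_*}_{x_j'}([0,R]\times Q)}^2\lesssim\sum_{\mathfrak c}\sum_JJ^{2/r_*}w_{\mathfrak c}(J)^2\lesssim R^{\frac2{d+1}+2\delta}\|f\|_2^2 .
$$
The kernel of $e^{it\Delta}P_4$ decays faster than any power of $|x|$ for $|t|\le R$, $|x|\ge CR$. So on the right we may replace $\|f\|_2$ by $\|(1+\operatorname{dist}(x,Q)/R)^{-10d}f\|_2$. Summing over $Q$, which is allowed because $r_*\ge2$, proves (\ref{unit}).

By Bernstein's inequality $\|w(t)\|_{L^2_{x_j}L^r_{x_j'}}\lesssim\|f\|_2$. Hence (\ref{unit}) also holds with $L^q_t$ in place of $L^2_t$. Now take $R\sim\lambda^2\tau$ and $\delta=\epsilon/4$, and rescale. The rescaling contributes the factor $\lambda^{-2/q+(d-1)\beta/2}$, and (\ref{B}) follows.
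\end{proof}

\begin{cor}\label{Cduh}
Let $\lambda,\tau,B$ be as above, and let $I=[t_0,t_1]$ with $|I|\le\tau$. Suppose that $\hat v(t)$ is supported in $|\xi|\le2\lambda$ and that $iv_t+\Delta v=f_*+f_0+\sum_{j=1}^df_j$ on $I$. Put
$$
Y=\|v(t_0)\|_2+\|f_*\|_{L^{q_0'}_tL^{r_0'}_x},\qquad Z=\|f_0\|_{L^{p'}_{t,x}}+B\sum_j\|f_j\|_{S_j^*(I)} .
$$
Then, with $C_0$ depending only on $d$ and $\alpha$,
$$
\|v\|_{L^p(I\times\R^d)}\le C_0Y+CZ,\qquad \|v\|_{S_j(I)}\lesssim B(Y+Z).
$$
\end{cor}

\begin{proof}
Apply $P_{2\lambda}^2$ to Duhamel's formula. Use the Strichartz estimates, Lemma \ref{Llin}, and their duals. The retarded estimates follow from the Christ--Kiselev lemma \cite{ChK}, since $p,q>2>p',q',q_0'$.
\end{proof}

The next lemma is where gauge invariance enters.

\begin{lem}\label{Lpw}
Let $K\ge4$, let $v$ be as in Section 2, and put $W=P_{K/4}(|v|^\alpha)$ and $G=G_K[v]$. Then, pointwise,
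\begin{gather}
\big|P_{K/4}\big(\N(v)-\N(P_{K/2}v)\big)\big|\lesssim G,\label{pw1}\\
\big|P_{K/4}\N(v)-W\,P_{K/4}v\big|+K^{-1}|\nabla W|\,|P_{K/4}v|\lesssim G.\label{pw2}
\end{gather}
\end{lem}

\begin{proof}
Fix $x$, and put $z=v(x)$ and $\theta=(\theta_1(x_1),\dots,\theta_d(x_d))$. The quantities $v^*,g,G$ are evaluated at $x$. We write $\O(y)$ for a function of $h\in\R^d$ bounded by $C\langle Kh\rangle^Cy$.

If $f=\psi_{2K}*f$, the Cauchy--Schwarz inequality gives
$$|f(x+h)|\lesssim\langle Kh\rangle^d\Big(\int\omega_K(h')|f(x+h')|^2dh'\Big)^{1/2}.$$
Apply this to $v$ and to $(\partial_j-i\theta_j(x_j))v$. Integrating the derivative of $t\mapsto e^{-it\theta\cdot h}v(x+th)$ over $[0,1]$, we find
\begin{equation}\label{pw3}
v(x+h)=\O(v^*),\qquad v(x+h)=e^{i\theta\cdot h}z+\O(g).
\end{equation}
We use two rules. First, if $f(x+h)=e^{i\theta\cdot h}z_0+\O(y)$ and $L\in\{K/4,K/2\}$, then
$$P_Lf(x+h)=\varphi(\theta/L)e^{i\theta\cdot h}z_0+\O(y).$$
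Second, $|\N(z_1)-\N(z_2)|\lesssim(|z_1|+|z_2|)^\alpha|z_1-z_2|$. They give
\begin{align*}
\N(v)(x+h)&=e^{i\theta\cdot h}\N(z)+\O(G),\\
\N(P_{K/2}v)(x+h)&=\varphi(2\theta/K)^{1+\alpha}e^{i\theta\cdot h}\N(z)+\O(G).
\end{align*}
Since $\varphi(4\theta/K)\big(1-\varphi(2\theta/K)^{1+\alpha}\big)=0$, the first rule now proves (\ref{pw1}). It also shows that
\begin{equation}\label{pw4}
P_{K/4}\N(v)(x)=\varphi(4\theta/K)\N(z)+O(G)=|z|^\alpha P_{K/4}v(x)+O(G).
\end{equation}

For every $\alpha>0$ one has
$$\big||z_1|^\alpha-|z|^\alpha\big|\,|z|\lesssim(|z_1|+|z|)^\alpha\big||z_1|-|z|\big|.$$
This is clear if $|z|\le2\big||z_1|-|z|\big|$, and follows from the mean value theorem otherwise. Together with (\ref{pw3}) and $|P_{K/4}v(x)|\le|z|+Cg$, it gives
$$\big(|v(x+h)|^\alpha-|z|^\alpha\big)P_{K/4}v(x)=\O(G).$$
Integrate this against $\psi_{K/4}(-h)$, which has integral one, and against $K^{-1}(\nabla\psi_{K/4})(-h)$, which has integral zero. With (\ref{pw4}) we obtain (\ref{pw2}).
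\end{proof}

Finally we record the mass, interaction Morawetz and local smoothing estimates.

\begin{lem}\label{Lmor}
Let $v\in C^1([0,T];L^2)$, with $\hat v(t)$ supported in $|\xi|\le2\lambda$, solve $iv_t+\Delta v=Wv+F$, where $W\in C([0,T];W^{1,\infty})$ is real. Put $b=\|v\|_{L^\infty_tL^2_x}$ and
$$
\E=\int_0^T\!\!\int\big(|F|+\lambda^{-1}|\nabla W||v|\big)\big(|v|+\lambda^{-1}|\nabla v|\big)\,dx\,dt .
$$
Then
\begin{gather}
\big|\|v(t)\|_2^2-\|v(0)\|_2^2\big|\le2\E,\label{m1}\\
\int_0^TD_\lambda[v]\,dt\le d\lambda b^4+C\lambda b^2\E,\label{m2}\\
\int_0^T\!\!\int\langle x\rangle^{-2}|\nabla v|^2dx\,dt\lesssim(\lambda+T)b^2+\lambda\E.\label{m3}
\end{gather}
\end{lem}

\begin{proof}
Fix $j$, and let $m,n,k$ be the functions (\ref{mnk}) with $K=\lambda$. The local laws for mass and momentum give
$$
\partial_tm=-2\partial_yn+s_0,\qquad \partial_tn=-\partial_y\big(2k-\tfrac12\partial_y^2m\big)+s_1,
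$$
where
\begin{align*}
s_0&=2\int\chi_\lambda(y-x_j)\Im(\bar vF)\,dx,\\
s_1&=\int\chi_\lambda(y-x_j)\Big(-|v|^2\partial_jW+2\Re(\bar F\partial_jv)-\partial_j\Re(\bar vF)\Big)dx .
\end{align*}
Since $\|\chi_\lambda\|_1=1$ and $\|\chi_\lambda'\|_1\lesssim\lambda$, we have $\|s_0\|_{L^1_{t,y}}\le2\E$ and $\|s_1\|_{L^1_{t,y}}\lesssim\lambda\E$. This already gives (\ref{m1}). Note also that $\|m\|_{L^1_y}\le b^2$ and $\|n\|_{L^1_y}\le2\lambda b^2$.

Let $\mathcal M=\iint\operatorname{sgn}(y-y')\,n(y)m(y')\,dy\,dy'$. Then $|\mathcal M|\le2\lambda b^4$, and integration by parts gives
$$
\frac{d\mathcal M}{dt}=4\int(km-n^2)\,dy+\int(\partial_ym)^2dy+O\big(b^2\|s_1\|_{L^1_y}+\lambda b^2\|s_0\|_{L^1_y}\big).
$$
Integrating in time and summing over $j$ proves (\ref{m2}). Similarly,
$$
\frac d{dt}\int n\arctan y\,dy=2\int\langle y\rangle^{-2}k\,dy+O\big(b^2+\|s_1\|_{L^1_y}\big).
$$
Since $\chi_\lambda*\langle\cdot\rangle^{-2}\gtrsim\langle\cdot\rangle^{-2}$, this proves (\ref{m3}).
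\end{proof}

\section{Preparatory Theory}

We recall the $L^2$ theory, see \cite{Ts} and \cite[Chapters 4--6]{Caz}. For $u_0\in L^2$ the solution $u=\Phi(u_0)$ belongs to $C(I;L^2)\cap L^p(I\times\R^d)$ for every compact interval $I$, and depends continuously on $u_0$ in this space. It is the only solution in $L^\infty(I;L^2)\cap L^p(I\times\R^d)$ when $0\in I$. It conserves the mass, and belongs to $C(\R;H^1)$ if $u_0\in H^1$. There are constants depending only on $d,\alpha$ such that
\begin{equation}\label{loc}
\|u\|_{L^p(I\times\R^d)}\le C\|u_0\|_2\qquad\text{if } |I|\le c'\|u_0\|_2^{-\kappa}.
\end{equation}

Given $A\ge1$, we call $(a_K)$ an \emph{$A$-envelope} for $u_0$ if, for all dyadic $K\ge1$,
$$
1\le a_1\le A,\qquad a_K\le a_{2K}\le2^\sigma a_K,\qquad \|P_Ku_0\|_2\le a_K .
$$
In particular $a_K\le AK^\sigma$. The following estimate will be proved in Section 6.

\begin{prop}\label{P}
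In Cases I and II there are $c,C_1,\eta>0$ and $q_1>1$ with the following property. For all $A,T\ge1$ there is $K_0=K_0(A,T)$ such that, if $u_0\in L^2$ has an $A$-envelope $(a_K)$, $u=\Phi(u_0)$ and $\lambda\ge K_0$, then
\begin{gather}
\|u_\lambda(t)\|_2^2\le\|P_\lambda u_0\|_2^2+\lambda^{-\eta}a_\lambda^2\qquad(0\le t\le T),\label{P1}\\
\|u_\lambda\|_{L^p(I\times\R^d)}\le C_1a_\lambda\qquad(I\subset[0,T],\ |I|\le ca_\lambda^{-\kappa}),\label{P2}\\
\|\langle x\rangle^{-1}\nabla u_\lambda\|_{L^2([0,T]\times\R^d)}\le C(A,T)\lambda^{1/2}a_\lambda,\label{P3}\\
\|\partial_tu_\lambda\|_{L^{q_1}([0,T];L^2)}\le C(\lambda,A,T).\label{P4}
\end{gather}
\end{prop}

\begin{proof}[Proof of Theorems \ref{T2} and \ref{T3}]
By time reversal we may work on $[0,T]$. Since $\sigma>0$,
$$
\|f\|_{H^s}^2\sim\sum_{\lambda\ge1}\lambda^{-2\sigma}\|P_\lambda f\|_2^2,\qquad
\|f-P_\Lambda f\|_{H^s}^2\lesssim\sum_{\lambda\ge\Lambda}\lambda^{-2\sigma}\|P_\lambda f\|_2^2 .
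$$

(a) Take $a_K=AK^\sigma$ with $A=1+CR$. Multiply (\ref{P1}) by $\lambda^{-2\sigma}$ and sum over $\lambda\ge K_0$. For $\lambda<K_0$ use $\|u_\lambda\|_2\le\|u_{K_0}\|_2$.

(b) Let $u_{0,n}\in L^2$ converge to $u_0$ in $H^s$, and let $u^n=\Phi(u_{0,n})$. These data have a common envelope $AK^\sigma$. By (\ref{P1}),
\begin{equation}\label{tail}
\lim_{\Lambda\to\infty}\ \sup_n\sup_{0\le t\le T}\|u^n(t)-P_\Lambda u^n(t)\|_{H^s}=0 .
\end{equation}
For each $\lambda$, the functions $P_\lambda u^n$ are bounded and equicontinuous in $C([0,T];L^2)$, by (\ref{P1}) and (\ref{P4}). We pass to a diagonal subsequence, in $\lambda$ and $T$, along which $u^n(t)\rightharpoonup u(t)$ in $H^s$ for every $t$, and $P_\lambda u^n\to P_\lambda u$ locally uniformly in $(t,x)$. The equicontinuity and (\ref{tail}) pass to the weak limit. Hence $u\in C([0,T];H^s)$ and $u(0)=u_0$.

The symbol of $P_{2\lambda}-P_\lambda$ is supported where $|\xi|\sim\lambda$, and $P_{2\lambda}-P_\lambda=(P_{2\lambda}-P_\lambda)P_{4\lambda}$. So (\ref{P3}) gives
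$$
\|\langle x\rangle^{-1}(P_{2\lambda}-P_\lambda)u^n\|_{L^2([0,T]\times\R^d)}\lesssim\lambda^{\sigma-1/2}.
$$
This is summable in $\lambda$, and therefore $u^n\to u$ in $L^2_{\rm loc}$. If $\alpha>1$, we are in Case II, and $2<1+\alpha<p$. By (\ref{P2}) the same differences are $O(\lambda^{\sigma(1+\kappa/p)})$ in $L^p([0,T]\times\R^d)$. For small $\sigma$, interpolation makes them summable in $L^{1+\alpha}_{\rm loc}$ too. In all cases $\N(u^n)\to\N(u)$ in $L^1_{\rm loc}$, so $u$ solves (\ref{NLS}).

(c) Suppose in addition that $u_0\in L^2$, and put $a=1+\|u_0\|_2$. Then
$$a_K^{(n)}=a+C\|u_{0,n}-u_0\|_{H^s}K^\sigma$$
is an $A$-envelope for $u_{0,n}$, with $A$ independent of $n$. For fixed $\lambda$ we have $a_\lambda^{(n)}\to a$. Let $u$ be any limit constructed in (b). By (\ref{P1}) and (\ref{P2}), $P_\lambda u$ is bounded in $L^\infty_tL^2_x\cap L^p_{t,x}$ uniformly in $\lambda$. By uniqueness, $u=\Phi(u_0)$, and so the whole sequence converges weakly.

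If $t_n\to t$, then $P_\lambda u^n(t_n)\rightharpoonup P_\lambda u(t)$ in $L^2$, and (\ref{P1}) gives
$$
\limsup_n\|P_\lambda(u^n(t_n)-u(t))\|_2^2\le\|u_0\|_2^2-\|P_\lambda u(t)\|_2^2+\lambda^{-\eta}a^2 .
$$
The right side tends to zero as $\lambda\to\infty$, because $u$ conserves the mass. With (\ref{tail}) this shows that $u^n(t_n)\to u(t)$ in $H^s$, which is the asserted uniform convergence.

Finally, $C(\R;H^s)$ with locally uniform convergence is a complete metric space. The points of $H^s$ at which $\Phi|_{L^2}$ has oscillation zero form a $G_\delta$ set, to which $\Phi$ extends continuously. We have just shown that this set contains $L^2$. The values of the extension are solutions by the proof of (b).
\end{proof}

\section{Ill-posedness Analysis}

We prove Theorem \ref{T1}. The first step is to check that the frequencies $1,2,3$ create the frequency $0$. For small $\varepsilon_0>0$ let $c_1=c_3=\varepsilon_0$ and $c_2=1$. Let $\Gamma$ be the mean value on $\mathbb T^2$ of
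$$
\Psi(y,t)=\N\Big(\sum_{k=1}^3c_ke^{i(ky-k^2t)}\Big).
$$
Put $X=-y+3t$, $Y=y-5t$ and $Z=\varepsilon_0(e^{iX}+e^{iY})$. Since $2y-4t=-(3X+Y)$,
$$\Psi=e^{-i(3X+Y)}(1+Z)^{1+\alpha/2}(1+\bar Z)^{\alpha/2}.$$
The map $(y,t)\mapsto(X,Y)$ preserves the Haar measure. In the binomial expansion, only terms $Z^{l+4}\bar Z^l$ contribute to the mean. Therefore
$$
\Gamma=4\binom{1+\alpha/2}{4}\varepsilon_0^4+O(\varepsilon_0^6).
$$
The binomial coefficient is nonzero for $0<\alpha\le1$. We fix $\varepsilon_0$ so that $\Gamma\ne0$.

By the assumption on $s$, we may choose $\gamma$ with
$$\max\Big(0,\frac12+s\Big)<\gamma<\frac1{2+2\alpha}.$$
For large $N$ put $a=N^{-\gamma}$ and $L=a^{1+\alpha}N^{1/2}$. Then $L\to\infty$. Let $\phi(t,x_1')$ be the free Schr\"odinger evolution of $e^{-|x_1'|^2}$ on $\R^{d-1}$, with $\phi=1$ if $d=1$. Let $\zeta\in C_c^\infty(\R)$ equal $1$ on $[-7,7]$. Define
$$
z=a\,\phi\sum_{k=1}^3c_k\,\zeta\Big(\frac{x_1}N-2kt\Big)e^{i(kNx_1-k^2N^2t)},\qquad u=\Phi(z(0)).
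$$
Then $\|z(0)\|_{H^s}\lesssim aN^{1/2+s}\to0$. For $0\le t\le1$ we have
$$|z|\lesssim a,\qquad \|\N(z)\|_2\lesssim L,\qquad \|iz_t+\Delta z\|_2\lesssim aN^{-3/2}=o(L).$$

Let $v=u-z$. Since $|y^\alpha-1|\le|y-1|$ for $y\ge0$ and $\alpha\le1$,
$$
\big|\Im\big((\N(u)-\N(z))\bar v\big)\big|=\big||u|^\alpha-|z|^\alpha\big|\,|\Im(z\bar v)|\le|z|^\alpha|v|^2 .
$$
The $L^2$ energy inequality and Gronwall's lemma give $\|v(t)\|_2\lesssim L$ on $[0,1]$.

Now take $0\le\zeta_0\in C_c^\infty(-1,1)$ with integral one, and test against
$$w=N^{-1/2}\zeta_0(x_1/N)\,\phi .$$
This function is bounded in every Sobolev space, uniformly in $N$. It satisfies $\|iw_t+\Delta w\|_2\lesssim N^{-2}$ and $\|w\|_{2/(1-\alpha)}\lesssim N^{-\alpha/2}$. Hence
$$
|\langle\N(u)-\N(z),w\rangle|\lesssim\int\big(a^\alpha|v|+|v|^{1+\alpha}\big)|w|\,dx\lesssim a^\alpha L+L^{1+\alpha}N^{-\alpha/2}=o(L).
$$
On the support of $w$ all the cutoffs in $z$ equal one. Thus $\langle z(t),w(t)\rangle\to0$, by integration by parts in $x_1$. The equation for $v$ now gives, for fixed $t\in(0,1]$,
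\begin{align*}
\langle u(t),w(t)\rangle&=-i\mu\int_0^t\langle\N(z),w\rangle\,dt'+o(L)\\
&=-i\mu L\int_0^t\!\!\int\Psi(N^2y,N^2t')\,\zeta_0(y)\,\|\phi(t')\|_{2+\alpha}^{2+\alpha}\,dy\,dt'+o(L)\\
&=-i\mu L\,\Gamma\int_0^t\|\phi(t')\|_{2+\alpha}^{2+\alpha}\,dt'+o(L).
\end{align*}
So $\|u(t)\|_{H^{s'}}\gtrsim L\to\infty$ for every $s'$. This proves Theorem \ref{T1}. \hfill$\Box$

\section{Nonlinear Estimates}

It remains to prove Proposition \ref{P}. Replacing $u_0$ by $P_nu_0$ and letting $n\to\infty$, we may assume that $u_0\in H^1$. Implicit constants in this section may depend on $A$, $T$ and the fixed parameters, but not on $u_0$, the envelope, $K$ or $\lambda$. The constants $c\le1$ and $C_1\ge2$ will depend only on $d$ and $\alpha$.

Put $\tau_K=ca_K^{-\kappa}$. Let $(\mathrm H_K)$ denote the three estimates
\begin{gather}
\|u_K\|_{L^\infty([0,T];L^2)}\le2a_K,\label{H1}\\
\|u_K\|_{L^p(I\times\R^d)}\le C_1a_K\qquad(I\subset[0,T],\ |I|\le\tau_K),\label{H2}\\
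\int_0^TD_K[u_K]\,dt\le17d\,Ka_K^4.\label{H3}
\end{gather}

\begin{lem}\label{L61}
If $C_1$ is large and $c$ is small, then $(\mathrm H_K)$ holds for all sufficiently large $K$, depending on $u_0$ and $T$.
\end{lem}

\begin{proof}
For large $K$ we have $\|u_0\|_2\le2a_K$. So (\ref{H1}) and (\ref{H2}) follow from mass conservation and (\ref{loc}). For $v=u_K(t)$ we have $m_j\le\|v\|_2\|\partial_jv\|_2$ and $\int k_j\,dy=\|\partial_jv\|_2^2$. Thus $D_K[u_K]\lesssim\|u(t)\|_{H^1}^4$ uniformly in $K$, which gives (\ref{H3}) for large $K$.
\end{proof}

We now assume $(\mathrm H_K)$ for all $K\ge4\lambda$, where $\lambda\ge K_0$. We shall deduce $(\mathrm H_\lambda)$ and (\ref{P1})--(\ref{P4}), provided that $K_0$ is large in terms of $A$ and $T$. By Lemma \ref{L61} and downward induction, this will prove the proposition.

Write $a=a_\lambda$ and $\tau=\tau_\lambda$. Since $a\le A\lambda^\sigma$ and $\kappa\sigma<1$, we have $\lambda^{-2}\le\tau\le1$ for large $K_0$. Let $B$ be given by (\ref{B}). Put $G_K=G_K[u_K]$ and
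$$
H=G_{4\lambda}+\sum_{K\ge8\lambda}|\psi_\lambda|*G_K .
$$

\begin{lem}\label{L62}
We have
\begin{equation}\label{eqA}
(i\partial_t+\Delta)u_\lambda=\mu P_\lambda\N(u_{4\lambda})+F_1=Wu_\lambda+F,
\end{equation}
where $W=\mu P_\lambda(|u_{4\lambda}|^\alpha)$ is real and
$$|F_1|+|F|+\lambda^{-1}|\nabla W||u_\lambda|\lesssim H.$$
\end{lem}

\begin{proof}
For each $t$, $\N(u_K)\to\N(u)$ in $L^{r_0'}$. Also $P_\lambda=P_\lambda P_{K/4}$ for $K\ge8\lambda$, and $u_{K/2}=P_{K/2}u_K$. Hence
$$
F_1=\mu P_\lambda\big(\N(u)-\N(u_{4\lambda})\big)=\mu\sum_{K\ge8\lambda}P_\lambda P_{K/4}\big(\N(u_K)-\N(P_{K/2}u_K)\big).
$$
Apply (\ref{pw1}) to each term. Then apply (\ref{pw2}) with $K=4\lambda$ and $v=u_{4\lambda}$.
\end{proof}

The next lemma controls the high-to-low interactions, and is where the threshold appears.

\begin{lem}\label{L63}
If $\epsilon$ is small enough, there is $\eta>0$ such that $H\le H_0+\sum_{j=1}^dH_j$, where the functions on the right are nonnegative and
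\begin{equation}\label{key}
\|H_0\|_{L^{p'}([0,T]\times\R^d)}+B\sum_j\|H_j\|_{S_j^*([0,T])}\lesssim\tau^{1/2}\lambda^{-2\eta}a .
\end{equation}
\end{lem}

\begin{proof}
Let $K\ge4\lambda$, and form $g_j$ and $v^*$ from $v=u_K(t)$. By (\ref{gv}), (\ref{H1}), (\ref{H3}) and H\"older's inequality in time,
\begin{equation}\label{GK}
\|g_j(v^*)^\beta\|_{S_j^*([0,T])}\lesssim\big(K^{-1}a_K^4\big)^{\beta/2}a_K^{1-\beta}=K^{-\beta/2}a_K^{1+\beta}.
\end{equation}
Convolution with $|\psi_\lambda|$ is bounded on all the spaces involved, uniformly in $\lambda$.

\medskip\noindent{\bf Case I.} Here $\beta=\alpha$, so we take $H_0=0$. We have $a_K\le(K/\lambda)^\sigma a$ and $\sigma(1+\alpha)<\alpha/2$. Therefore (\ref{GK}) can be summed over $K$, and
$$\sum_j\|H_j\|_{S_j^*}\lesssim\lambda^{-\alpha/2}a^{1+\alpha}.$$
Since $a\lesssim\lambda^\sigma$ and $\tau^{-1}\lesssim\lambda^{\kappa\sigma}$, we get $\tau^{-1/2}B\lambda^{-\alpha/2}a^\alpha\lesssim\lambda^{\epsilon-\Theta}$, where
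$$
\Theta=\frac\alpha2-\frac{(d-1)(\alpha-\nu)}2-\sigma\Big(\alpha+\frac{(d-1)\nu\kappa}4\Big).
$$
It suffices to check that $\Theta>0$.

If $\alpha\le\frac2{d+1}$, then $\nu=\alpha$ and
$$\frac{(d-1)\nu\kappa}4=\frac{(d-1)\alpha^2}{4-d\alpha}\le1.$$
Hence $\Theta\ge\frac\alpha2-\sigma(1+\alpha)>0$.

Otherwise $d=2$ and $\frac23<\alpha\le1$. Then $\nu=\frac23$ and $\kappa\le2$, so
$$
3\Theta\ge1-\sigma(1+3\alpha)>1-\frac{\alpha(1+3\alpha)}{2+2\alpha}=\frac{(1-\alpha)(2+3\alpha)}{2+2\alpha}\ge0 .
$$

\medskip\noindent{\bf Case II.} Here $\beta=\nu<\alpha<4/d$, and $B\le\lambda^\epsilon$. Let $\delta=\frac{\beta}{4(\alpha-\beta)}$. According as $v^*\le K^\delta$ or $v^*>K^\delta$, and using $g\lesssim v^*$, we find
$$
G_K\lesssim K^{\beta/4}\sum_jg_j(v^*)^\beta+K^{-\delta(4/d-\alpha)}(v^*)^{p-1}.
$$
The terms of the first kind go into $H_j$ and are estimated by (\ref{GK}). The last term goes into $H_0$. Lemma \ref{L21} and (\ref{H2}) give
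$$\|(v^*)^{p-1}\|_{L^{p'}_{t,x}}\le\|u_K\|_{L^p([0,T]\times\R^d)}^{p-1}\lesssim a_K^{(1+\kappa/p)(p-1)}.$$
Put $\eta_0=\min\big(\beta/4,\ \delta(4/d-\alpha)\big)>0$. Each term is $O(K^{-\eta_0+C\sigma})$ in its norm, with $C=C(d,\alpha)$. For small $\sigma$ we can sum over $K$. The left side of (\ref{key}) is then $O(\lambda^{\epsilon-\eta_0+C\sigma})$. As $a\ge1$ and $\tau^{-1}\lesssim\lambda^{\kappa\sigma}$, (\ref{key}) follows when $\sigma$ and $\epsilon$ are small in terms of $d,\alpha$.
\end{proof}

\begin{lem}\label{L64}
For suitable $C_1$ and $c$, and large $K_0$, every interval $I\subset[0,T]$ with $|I|\le\tau$ satisfies
$$\|u_\lambda\|_{L^p(I\times\R^d)}\le C_1a,\qquad \|u_\lambda\|_{S_j(I)}\lesssim Ba .$$
\end{lem}

\begin{proof}
Since $\sigma<\frac14$, we have $a_{4\lambda}\le2a$. Hence $\|u_\lambda(t)\|_2\le\|u_{4\lambda}(t)\|_2\le4a$, and $I$ is covered by at most $2^\kappa+1$ intervals of length $\tau_{4\lambda}$. The pair $(q_0,r_0)$ interpolates between $(\infty,2)$ and $(p,p)$. So $(\mathrm H_{4\lambda})$ and H\"older's inequality give
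$$
\|P_\lambda\N(u_{4\lambda})\|_{L^{q_0'}(I;L^{r_0'})}\le C'\tau^{1-\frac{d\alpha}4}(C_1a)^{1+\alpha}=C'c^{1-\frac{d\alpha}4}C_1^{1+\alpha}a,
$$
with $C'=C'(d,\alpha)$. By Lemmas \ref{L62} and \ref{L63} we can split $F_1=f_0+\sum_jf_j$ with $|f_0|\lesssim H_0$ and $|f_j|\lesssim H_j$. Corollary \ref{Cduh}, applied to the first equation in (\ref{eqA}), gives the bound in $S_j(I)$, and also
$$
\|u_\lambda\|_{L^p(I\times\R^d)}\le C_0\big(4+C'c^{1-\frac{d\alpha}4}C_1^{1+\alpha}\big)a+C\lambda^{-2\eta}a .
$$
Choose $C_1\ge6C_0$, then $c$ so that $C'c^{1-d\alpha/4}C_1^{1+\alpha}\le1$, both compatible with Lemma \ref{L61}. Finally choose $K_0$ large.
\end{proof}

We can now finish the induction. Lemma \ref{L64} gives (\ref{P2}), which is (\ref{H2}) for $K=\lambda$. The splitting in its proof and Bernstein's inequality give (\ref{P4}), with $q_1=\min(p',q',q_0')$.

Cover $[0,T]$ by $O(\tau^{-1})$ intervals of length $\tau$. Since $p,q>2$,
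$$
\|u_\lambda\|_{L^p([0,T]\times\R^d)}+B^{-1}\sum_j\|u_\lambda\|_{S_j([0,T])}\lesssim\tau^{-1/2}a .
$$
The same bound holds for $\lambda^{-1}\nabla u_\lambda=\lambda^{-1}(\nabla\psi_{2\lambda})*u_\lambda$. Apply Lemma \ref{Lmor} to the second equation in (\ref{eqA}). By Lemma \ref{L62}, H\"older's inequality and (\ref{key}),
$$
\E\lesssim\int_0^T\!\!\int H\big(|u_\lambda|+\lambda^{-1}|\nabla u_\lambda|\big)\,dx\,dt\lesssim\lambda^{-2\eta}a^2 .
$$
For large $K_0$, (\ref{m1}) now gives (\ref{P1}), and hence (\ref{H1}) for $K=\lambda$. With $b\le2a$, (\ref{m2}) gives
$$\int_0^TD_\lambda[u_\lambda]\,dt\le\big(16d+C\lambda^{-2\eta}\big)\lambda a^4\le17d\,\lambda a^4,$$
which is (\ref{H3}). Finally (\ref{m3}) gives (\ref{P3}). This proves Proposition \ref{P}, and with it Theorems \ref{T2} and \ref{T3}. \hfill$\Box$

\end{document}
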